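\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[T1]{fontenc}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\bfS}{\mathbf S}
\newcommand{\T}{\mathsf T}
\newcommand{\II}{\mathrm{II}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\dbar}{\bar\partial}
\renewcommand{\d}{\mathrm d}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\renewcommand{\epsilon}{\varepsilon}

\newtheorem*{maintheorem}{Main Theorem}
\newtheorem*{maincorollary}{Main Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}

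\title{K\"ahler limits of closed minimal submanifolds in spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct closed minimal submanifolds of round spheres whose induced metrics converge smoothly to a complex hyperbolic metric, in every complex dimension at least two and for every sufficiently negative curvature. We also determine all the metrics on a closed surface of genus at least two that arise, on finite covers, as limits of minimal surfaces in spheres whose radius tends to infinity. They are exactly the metrics locally induced by holomorphic curves in Hilbert space.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

By a theorem of Robert Bryant \cite{Bryant}, the induced metric of a minimal surface in a round sphere is never hyperbolic. It can nevertheless be almost hyperbolic. Building on work of Antoine Song \cite{Song}, Michele Ancona, Fran\c cois Labourie, Anna Roig-Sanchis and J\'er\'emy Toulisse \cite{ALRT} found closed minimal surfaces whose curvature tends smoothly to $-8$. This answered Shing-Tung Yau's question on negatively curved minimal surfaces, which Riccardo Caniato \cite{Caniato} has since settled in $\bfS^4$. These results lead to a broader question: which geometries are limits of closed minimal submanifolds of spheres? We study it for K\"ahler geometries, and obtain in particular:

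\begin{maincorollary}
For every $n\geq2$ and every large enough $c$, there is a sequence of closed immersed minimal submanifolds of real dimension $2n$ in unit spheres which converges smoothly, uniformly in the base point, to the complex hyperbolic space of holomorphic curvature $-c$.
\end{maincorollary}

Thus every sphere of large dimension contains a closed minimal submanifold of negative sectional curvature which is diffeomorphic to a quotient of the complex $n$-ball.

The constructions of \cite{Song,ALRT} rest on strongly convergent representations with finite image. David Gao, Srivatsav Kunnawalkam Elayavalli, Aareyan Manzoor and Gregory Patchell \cite{GKMP} produced such representations for virtually special groups, and proposed using them to find minimal submanifolds with a canonical limit shape in higher dimensions. Cocompact complex hyperbolic lattices are not virtually special when $n\geq 2$, by a result of Pierre Py \cite{Py}, and our construction follows a different route.

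Let $\bfS^N(R)$ be the round sphere of radius $R$. Given $R$ in $(0,\infty]$, we call a closed Riemannian manifold $(M,g)$ a \emph{minimal limit of radius $R$} if there are finite covers $\pi_l:M_l\to M$ and minimal immersions $M_l\to\bfS^{N_l}(R_l)$, with induced metrics $g_l$, such that
\[
R_l\longrightarrow R\qquad\text{and}\qquad \Vert g_l-\pi_l^*g\Vert_{C^k}\longrightarrow0\quad\text{for all }k~.
\]
In this language, \cite{ALRT} provides hyperbolic surfaces which are minimal limits of radius $\sqrt8$. A \emph{Calabi metric} is a K\"ahler metric which is locally induced by holomorphic immersions into a complex Hilbert space. Eugenio Calabi \cite{Calabi} characterized these metrics by explicit inequalities on the Taylor coefficients of a potential.

\begin{maintheorem}\leavevmode
\begin{enumerate}
\item\label{it:ball} Let $M$ be a closed complex hyperbolic manifold of complex dimension $n\geq2$, defined by a congruence arithmetic lattice, with $b_1(M)>0$. There is a finite $R_0$ such that $M$ is a minimal limit of radius $R$ for every $R$ in $[R_0,\infty]$.
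\item\label{it:surface} A metric on a closed oriented surface of genus at least $2$ is a minimal limit of infinite radius if and only if it is a Calabi metric. In that case the minimal surfaces can be chosen embedded.
\item\label{it:symmetric} A Hermitian symmetric space of noncompact type has a closed quotient which is a minimal limit of infinite radius if and only if it is a product of complex hyperbolic spaces.
\end{enumerate}
\end{maintheorem}

Manifolds as in item \eqref{it:ball} exist for every $n$, by a theorem of David Kazhdan \cite{Kazhdan}, so the Main Corollary follows by scaling. Item \eqref{it:surface} says that, at infinite radius, closing up a minimal surface imposes no condition beyond the local one. It yields an infinite dimensional family of limits with nonconstant negative curvature, see Remark \ref{rem:examples}. We do not classify the limits of finite radius: in particular, item \eqref{it:symmetric} leaves open whether irreducible spaces of higher rank occur there.

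Here is the idea of the proof. Song's method uses representations close to the regular one, whereas we use representations which are almost trivial in one direction. A sphere of large radius then looks flat, and holomorphic $1$-forms provide exact solutions of the flat problem. Section \ref{sec:albanese} bends the Albanese map of a K\"ahler manifold into a closed minimal submanifold of a sphere. Section \ref{sec:forms} shows that every Calabi metric on a closed surface is approximated by Albanese maps of finite covers. Section \ref{sec:hecke} keeps the radius fixed, by averaging one eigenfunction over Hecke correspondences.

\section{Minimal submanifolds and results of Simons and Calabi}

\subsection{Flat bundles}\label{sec:flat}

Throughout, $M$ is closed and connected, of real dimension $m$. An orthogonal or unitary representation $\rho$ of $\pi_1(M)$ on a Hilbert space defines a flat bundle $E_\rho$, whose sections are the $\rho$-equivariant maps on the universal cover $\widetilde M$.

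We shall use two standard facts. First, the Sobolev inequalities and the $L^2$ elliptic estimates for the Laplacian of a metric connection hold with constants independent of the rank of the bundle. They depend only on the base, and on operator norm bounds for the curvature and its derivatives. Second, after fixing a free ultrafilter, a sequence of flat bundles has an \emph{ultralimit}, associated with the ultraproduct of the representations. A sequence of sections bounded in every $C^k$ defines a smooth section of the ultralimit. Derivatives, scalar products and integrals of scalar products pass to the limit.

\subsection{Jacobi fields}

Let $E$ be a flat bundle and $\d F$ a closed, pointwise injective, $E$-valued $1$-form. Locally, $F$ is an immersion into a Hilbert space. Its induced metric, normal bundle $N\subset E$ and second fundamental form $\II$ are defined on $M$. When $F$ is minimal, the Hessian of the volume is given by the \emph{Jacobi operator}
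\[
\mathcal J\xi=(\nabla^\perp)^*\nabla^\perp\xi-\sum_{a,b}\langle\II_{ab},\xi\rangle\,\II_{ab}~,
\]
whose kernel consists of the \emph{Jacobi fields}. For an immersion into a sphere of radius $R$, one subtracts the further term $mR^{-2}\xi$. The following is due to James Simons \cite[Section 3.5]{Simons}.

\begin{proposition}[\sc Simons]\label{prop:Simons}
Assume that $M$ is a complex manifold, $E$ is unitary and $F$ is holomorphic. Then $\mathcal J\geq0$, and the Jacobi fields are the holomorphic sections of $N=E/\T M$. If moreover $H^1(M,\T M)=0$, every Jacobi field is the normal part of a parallel section of $E$.
\end{proposition}

\begin{proof}
Simons shows that $\langle\mathcal J\xi,\xi\rangle$ is a positive multiple of $|\dbar_N\xi|^2$, up to the divergence of an intrinsically defined vector field. The computation is local and does not involve the rank of $E$. This gives the first statement.

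If $\xi$ is a Jacobi field, then $\dbar_E\xi$ is a $\dbar$-closed form with values in $\T M$. When $H^1(M,\T M)=0$ it equals $\dbar X$ for some vector field $X$. Then $\xi-\d F(X)$ is a holomorphic section of a flat unitary bundle on a closed K\"ahler manifold, so it is parallel.
\end{proof}

\subsection{The local obstruction}

The next lemma is an observation of Marcos Dajczer and Lucio Rodr\'iguez \cite{DR}.

\begin{lemma}\label{lem:pluri}
If $F$ is a minimal isometric immersion of a K\"ahler manifold into a real Hilbert space, then $\partial F$ is holomorphic.
\end{lemma}

\begin{proof}
Let $(e_a)$ be a unitary frame of type $(1,0)$, and extend scalar products bilinearly. The curvature tensor vanishes on $(e_a,e_b,\bar e_b,\bar e_a)$, so the Gau\ss{} equation reads
\[
|\II(e_a,\bar e_b)|^2=\langle\II(e_a,\bar e_a),\II(e_b,\bar e_b)\rangle~.
\]
By minimality, the sum of the right-hand sides is zero. Hence $\partial\dbar F=0$.
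\end{proof}

\begin{proposition}\label{prop:necessary}
A K\"ahler metric which is a minimal limit of infinite radius is a Calabi metric.
\end{proposition}

\begin{proof}
Lift a small ball of $M$, centered at $o$, to the covers $M_l$. The immersions $u_l$ satisfy $\Delta_{g_l}u_l=-mR_l^{-2}u_l$, and the right-hand side has norm $m/R_l$. By elliptic estimates, $u_l-u_l(o)$ is locally bounded in every $C^k$. Its ultralimit $F$ is isometric and harmonic, hence minimal. By Lemma \ref{lem:pluri}, $\partial F$ is a closed holomorphic form. As $g$ is Hermitian, $g=2|\partial F|^2$. A primitive of $\sqrt2\,\partial F$ is therefore a holomorphic isometric immersion.
\end{proof}

Calabi \cite{Calabi} proved that holomorphic isometric immersions into Hilbert space are unique up to affine unitary maps between their spans. They can therefore be continued along paths, and one gets:

\begin{theorem}[\sc Calabi]\label{thm:Calabi}
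If $g$ is a Calabi metric on $M$, there are a unitary representation $\rho$ of $\pi_1(M)$ and a holomorphic $E_\rho$-valued $1$-form $\omega$ such that $g=|\omega|^2$.
\end{theorem}

\begin{remark}\label{rem:examples}
Let $(M,g_0)$ be a closed hyperbolic surface. If $\varphi_w$ is an automorphism of the unit disc sending $w$ to $0$, then $4|\d\varphi_w|^2=\cosh^{-4}(d(\cdot,w)/2)\,g_0$. So every nonzero $\pi_1(M)$-invariant positive Radon measure $\mu$ on the disc gives a Calabi metric
\[
\Big(\int\cosh^{-4}\big(\tfrac12d(\cdot,w)\big)\,\d\mu(w)\Big)\,g_0~.
\]
This kernel acts on an eigenfunction of eigenvalue $\frac14+r^2$ by a fixed multiple of $\Gamma(\frac32+ir)\Gamma(\frac32-ir)$, which is never zero. Thus, for every finite sum $f$ of eigenfunctions, $(1+\epsilon f)g_0$ is a Calabi metric when $\epsilon$ is small.
\end{remark}

\section{From the Albanese torus to the sphere}\label{sec:albanese}

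\begin{definition}
A K\"ahler metric on $M$ is a \emph{rigid Albanese metric} if the following hold: the Albanese map is an immersion, the metric is induced by a flat K\"ahler metric on the Albanese torus, and every holomorphic section of the normal bundle comes from a translation.
\end{definition}

The last condition means that the map $H^1(\T M)\to H^1(\mathcal O_M)\otimes H^0(\Omega^1_M)^*$ is injective. For a nonhyperelliptic curve this is dual to Max Noether's theorem, which says that products of holomorphic $1$-forms span the quadratic differentials. For a closed complex hyperbolic manifold of complex dimension at least $2$, one has $H^1(\T M)=0$ by Calabi and Edoardo Vesentini \cite{CV}. A product of rigid Albanese metrics is again one.

\begin{theorem}[\sc Bending the Albanese map]\label{thm:bend}
Let $g$ be a rigid Albanese metric on $M$ and $b=b_1(M)$. For every large $R$, there are a finite abelian cover $M_R$ of $M$ and a minimal immersion of $M_R$ into $\bfS^{2b-1}(R)$, whose induced metric is the pullback of a metric $g_R$ on $M$. As $R\to\infty$, $g_R$ converges smoothly to $g$. If the Albanese map is an embedding, so are these immersions.
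\end{theorem}

Write the Albanese torus as $\R^b/\Lambda$ in orthonormal coordinates, and let $F=(F_1,\dots,F_b):\widetilde M\to\R^b$ be the lifted Albanese map. Then $\d F_j=\re\beta_j$, where $(\beta_j)$ is an orthonormal basis of $V=H^0(\Omega^1_M)$, seen as a \emph{real} Euclidean space. We shall wind each coordinate $F_j$ around a large circle. The radii of these circles are unknowns, and solving for them requires a good choice of coordinates.

\subsection{A choice of coordinates}

We regard the elements of $V$ as holomorphic functions on the total space $\T M$. Since $g$ is Hermitian, $\sum\beta_j^2=0$.

\begin{lemma}\label{lem:basis}
The orthonormal basis $(\beta_j)$ can be chosen so that every real relation $\sum\delta_j\beta_j^2=0$ has $\delta_1=\dots=\delta_b$.
\end{lemma}

\begin{proof}
For nonzero real subspaces $A$ and $B$ of $V$, let $AB$ be the real span of the products. We first prove an inequality of Cauchy--Davenport type:
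\begin{equation}\label{eq:CD}
\dim_\R AB\geq\dim_\R A+\dim_\R B-2~.
\end{equation}
Expand in Taylor series at a point of $\T M$, and order the monomials by degree, then lexicographically. For a monomial $\mu$, let $A_\mu\subset\C$ be the real space of coefficients of $\mu$ in those elements of $A$ that contain no smaller monomial. Then $\dim A=\sum_\mu\dim A_\mu$. Let $\mu_1<\dots<\mu_s$ be the monomials with $A_\mu\neq0$, and $\nu_1<\dots<\nu_t$ those for $B$. The monomials
\[
\mu_1\nu_1,\ \dots,\ \mu_s\nu_1,\ \mu_s\nu_2,\ \dots,\ \mu_s\nu_t
\]
are distinct, and $\dim(AB)_{\mu_i\nu_j}\geq\max(\dim A_{\mu_i},\dim B_{\nu_j})$. Summing gives $\dim AB\geq\dim A+\dim B-\dim B_{\nu_1}$, hence \eqref{eq:CD}.

Now choose the basis so that the real span $W$ of the $\beta_j^2$ has maximal dimension $r$. Suppose there is a relation $\delta$ with nonconstant coefficients, so that $r\leq b-2$. Let $A$ be the span of the $\beta_i$ with $\delta_i=\delta_1$, and $B$ the span of the others.

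Take $\beta_i$ in $A$ and $\beta_j$ in $B$, and rotate this pair by a small angle $s$. By maximality, the span $W_s$ of the new squares still has dimension $r$, so it depends continuously on $s$. It contains
\[
\sum_k\delta_k\beta_k(s)^2=2s(\delta_i-\delta_j)\beta_i\beta_j+O(s^2)~.
\]
Dividing by $s$ shows that $\beta_i\beta_j$ lies in $W$. Hence $AB\subset W$, and \eqref{eq:CD} forces $W=AB$.

If we replace the basis of $A$ by a nearby orthonormal basis of $A$, the relation $\delta$ persists and the squares still span a space of dimension $r$. By the same argument this space is $AB$. Thus $AB$ contains the squares of all vectors of $A$ near $\beta_1$, and by polarization it contains $AA$. So $W$ contains $\beta_1V$, which has real dimension $b$. This is a contradiction.
\end{proof}

We fix such a basis, and set
\[
w_j=\frac1{m\Vol(M)}\int_M|\d F_j|^2~,\qquad H=\Big\{\delta\in\R^b~\Big\vert~\sum w_j\delta_j=0\Big\}~.
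\]
The $w_j$ are positive with sum $1$. Let $\mathcal X$ be the space of sections of $N\subset M\times\R^b$ that are $L^2$-orthogonal to the normal parts of constant vectors. By rigidity and Proposition \ref{prop:Simons}, $\mathcal J$ is positive definite on $\mathcal X$.

For a scalar product $S$ on $\R^b$ close to the standard one $I$, the function $\xi\mapsto\Vol\big(M,(F+\xi)^*S\big)$ thus has a unique small critical point in $\mathcal X$. Let $\mathcal W(S)$ be its critical value.

\begin{lemma}\label{lem:hessian}
The function $\delta\mapsto\mathcal W(I+\operatorname{diag}\delta)$ on $H$ has a critical point at $0$, with negative definite Hessian.
\end{lemma}

\begin{proof}
If $S$ is Hermitian, $F$ is minimal for $S$. Writing $n=m/2$ and $\omega_S$ for the K\"ahler form of $F^*S$, we get
\begin{equation}\label{eq:W}
\mathcal W(S)=\int_M\frac{\omega_S^n}{n!}~,\qquad \d_S\mathcal W(D)=\frac12\int_M\operatorname{tr}_{F^*S}(F^*D)\,\frac{\omega_S^n}{n!}~.
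\end{equation}
Let $D=\operatorname{diag}\delta$ with $\delta$ in $H$. By the definition of $w_j$, we have $\d_I\mathcal W(D)=0$.

Split $D=D'+D''$, where $D'$ is Hermitian and $D''$ is the real part of a complex quadratic form. By \eqref{eq:W}, $\d_S\mathcal W(D'')=0$ for every Hermitian $S$. Hence $\d_I\mathcal W(D')=0$, and $D'$ and $D''$ are orthogonal for the Hessian $Q$ of $\mathcal W$ at $I$.

If $n=1$, then $Q(D',D')=0$. Otherwise, $D'$ defines a closed real $(1,1)$-form $\eta$ with $\int\eta\wedge\omega_I^{n-1}=0$, and the Hodge index theorem gives
\[
Q(D',D')=\frac1{(n-2)!}\int_M\eta^2\wedge\omega_I^{n-2}\leq0~.
\]
Since $\mathcal J$ is positive on $\mathcal X$, $Q$ is at most the Hessian of $S\mapsto\Vol(M,F^*S)$. The tensor $F^*D''=\frac12\re\sum\delta_j\beta_j^2$ is trace free, so
\[
Q(D'',D'')\leq-\frac12\int_M|F^*D''|^2~.
\]
By Lemma \ref{lem:basis}, this is negative unless all $\delta_j$ are equal, which in $H$ means $\delta=0$.
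\end{proof}

\subsection{Proof of Theorem \ref{thm:bend}}

\subsubsection*{The equations}
Let $\tau=R^{-2}$ and let $A$ be a real $b\times b$ matrix close to $I$. Our unknowns are $\xi$ in $\mathcal X$, $\delta$ in $H$, and a function $\sigma:M\to H$ of mean zero for $g$. Put
\[
\theta=AF+\xi~,\qquad p_j=1+\delta_j+\tau\sigma_j~,\qquad
u_j=R\sqrt{w_jp_j}\,\exp\Big(\frac{i\theta_j}{R\sqrt{w_j}}\Big)~.
\]
As $\sum w_jp_j=1$, the map $u$ sends $\widetilde M$ to $\bfS^{2b-1}(R)\subset\C^b$. Its induced metric is
\begin{equation}\label{eq:metric}
\sum_jp_j\,\d\theta_j^2+\tau\sum_j\frac{w_j}{4p_j}\,\d\sigma_j^2~.
\end{equation}
This metric descends to $M$, and makes sense for all real $\tau$ near $0$. Let $\mathcal V$ be its volume. The derivative of $\mathcal V$ in $\sigma$ is $\tau\mathcal S$, where
\[
\mathcal S(\dot\sigma)=\sum_j\int_M\Big(\frac12\dot\sigma_j|\d\theta_j|^2+\frac{w_j}{4p_j}\langle\d\sigma_j,\d\dot\sigma_j\rangle-\frac{\tau w_j}{8p_j^2}\dot\sigma_j|\d\sigma_j|^2\Big)~.
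\]
Here the norms and the volume form are those of \eqref{eq:metric}. Consider the system
\begin{equation}\label{eq:system}
\partial_\xi\mathcal V=0~,\qquad\partial_\delta\mathcal V=0~,\qquad\mathcal S=0~.
\end{equation}
Taking $L^2$ gradients for $g$, its left-hand side is a smooth map from the $C^{2,\alpha}$ version of the space of unknowns to the $C^{0,\alpha}$ version. It depends smoothly on $(A,\tau)$.

\subsubsection*{Solving the equations}
At $(A,\tau)=(I,0)$ the first two equations do not involve $\sigma$, and they hold at $\xi=0$, $\delta=0$. The third is then a Poisson equation for $H$-valued functions of mean zero. It has a unique solution $\sigma_0$.

The linearization at $(0,0,\sigma_0)$ is block triangular. The $\sigma$ block is a Laplacian on functions of mean zero. The $(\xi,\delta)$ block contains the invertible operator $\mathcal J|_{\mathcal X}$, and its Schur complement is the Hessian of Lemma \ref{lem:hessian}. So both blocks are invertible.

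The implicit function theorem solves \eqref{eq:system} for all $(A,\tau)$ near $(I,0)$. By elliptic regularity the solutions are smooth, and converge smoothly to $(0,0,\sigma_0)$ as $(A,\tau)\to(I,0)$. In particular \eqref{eq:metric} converges smoothly to $g$.

\subsubsection*{Minimality}
Let $\tau>0$. By \eqref{eq:system}, the volume is stationary under all $H$-valued variations of $p$, and under the variations of $\theta$ that lie in $\mathcal X$. It is also invariant under diffeomorphisms of $M$ and translations of $\theta$. Hence it is stationary under all variations of $\theta$ of the form
\[
\d\theta(X)+\dot\xi+c~,
\]
where $X$ is a vector field, $\dot\xi\in\mathcal X$ and $c\in\R^b$. For $\theta=F$, these fill $C^{1,\alpha}(M,\R^b)$. Surjectivity is an open condition, so the same holds for $\theta$ near $F$. Therefore $u$ is minimal.

\subsubsection*{Closing up}
Let $(e_j)$ be the standard basis of $\R^b$, and $\ell_j$ a point of $\Lambda$ nearest to $2\pi R\sqrt{w_j}\,e_j$. Define $A$ by $A\ell_j=2\pi R\sqrt{w_j}\,e_j$. Then $A=I+O(1/R)$, so the construction applies for $R$ large. The $\ell_j$ span a finite index sublattice $\Lambda_R$ of $\Lambda$. The map $u$ is invariant under every element of $\pi_1(M)$ whose period lies in $\Lambda_R$. Hence it descends to the cover $M_R$ with group $\Lambda/\Lambda_R$.

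Assume finally that the Albanese map is an embedding. For $R$ large, $F+A^{-1}\xi$ also induces an embedding of $M$ into $\R^b/\Lambda$. If $u(x)=u(y)$, the values of $F+A^{-1}\xi$ at $x$ and $y$ agree modulo $\Lambda_R$. So $y=\gamma x$, where $\gamma$ has its period in $\Lambda_R$, and $x=y$ in $M_R$. \qed

\section{Holomorphic forms on finite covers}\label{sec:forms}

In this section $M$ is a closed Riemann surface of genus at least $2$, with a fixed background metric. We write $\Vert\cdot\Vert$ for $L^2$ norms.

\begin{theorem}[\sc Approximation of Calabi metrics]\label{thm:approx}
Every Calabi metric on $M$ is a smooth limit of metrics whose pullback to some finite cover is a finite sum $\sum|\omega_a|^2$, where the $\omega_a$ are holomorphic $1$-forms.
\end{theorem}

For the hyperbolic metric, this is Kazhdan's theorem on Bergman metrics in towers of covers. Hyungryul Baik, Farbod Shokrieh and Chenxi Wu \cite{BSW} extended it to the Bergman metrics of infinite Galois covers.

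\subsection{Finite representations}

We use two results. The first is due to Alexander Lubotzky and Yehuda Shalom \cite{LS}, the second to Charles Bordenave and Beno\^it Collins \cite{BC}.

\begin{theorem}[\sc Lubotzky--Shalom]\label{thm:FD}
Every unitary representation of $\pi_1(M)$ is weakly contained in the direct sum of the representations with finite image.
\end{theorem}

\begin{theorem}[\sc Bordenave--Collins]\label{thm:BC}
The free group $F_2$ has a sequence of finite dimensional unitary representations with finite image, in which the norm of each element of $\C[F_2]$ tends to its norm in the regular representation.
\end{theorem}

By Theorem \ref{thm:FD}, a holomorphic form with values in $E_\rho$ can be imitated by an almost holomorphic form with finite monodromy. However, the finite representation may have almost invariant vectors, and then the error cannot be corrected. We remove such vectors by twisting over two handles of a long cyclic cover.

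Choose a nonseparating simple closed curve disjoint from a one-holed torus in $M$, and let $\phi:\pi_1(M)\to\Z$ be the intersection number with this curve. Fix a smooth function $x$ on $\widetilde M$ with $x\circ\gamma=x+\phi(\gamma)$. Let $M^L$ be the cyclic cover of degree $L\geq2$ defined by $\phi$, on which $x$ is defined modulo $L$. Let $\Sigma\subset M^L$ be the image of two fixed consecutive lifts of the one-holed torus to the infinite cyclic cover.

\begin{lemma}\label{lem:gap}
There is a constant $C$ with the following property. For every $L$ and every flat unitary bundle $E'$ of finite rank on $M^L$, there is a nonzero flat unitary bundle $E''$, of finite rank and finite monodromy and with trivial holonomy outside $\Sigma$, such that
\[
\Vert f\Vert\leq CL\,\Vert\nabla f\Vert\quad\text{for all sections $f$ of }E'\otimes E''~.
\]
Consequently, every $2$-form $\zeta$ with values in $E'\otimes E''$ equals $\dbar\eta$ for a $(1,0)$-form $\eta$ with $\Vert\eta\Vert\leq CL\Vert\zeta\Vert$.
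\end{lemma}

\begin{proof}
Collapse the complement of $\Sigma$ to a point, and project each of the two resulting tori to a circle. This defines a map $\pi_1(M^L)\to F_2$. It sends two elements $a,b$ of $\ker\phi$, independent of $L$, to free generators. Let $E''$ be given by one of the representations $\kappa$ of Theorem \ref{thm:BC}, and let $\rho'$ be the monodromy of $E'$.

The convergence of norms extends to polynomials with matrix coefficients of a fixed size. By Fell's absorption principle, the norm of
\[
\sum_{s\in\{a^{\pm1},b^{\pm1}\}}\rho'(s)\otimes\kappa(s)
\]
therefore tends to $2\sqrt3$. Choose $\kappa$ so that it is at most $7/2$. Then every vector $v$ of the tensor product satisfies
\[
|v|^2\leq2\big(|av-v|^2+|bv-v|^2\big)~.
\]

Fix a small ball $B$ in $\widetilde M$, and a larger ball containing $B$, $aB$ and $bB$. Let $v$ be the mean of the lift of $f$ over the larger ball. By equivariance and the Poincar\'e inequality, $|av-v|$ and $|bv-v|$ are at most $C\Vert\nabla f\Vert$. Hence $\Vert f\Vert_{L^2(B)}\leq C\Vert\nabla f\Vert$. Applying the Poincar\'e inequality to $|f|$ along the chain of $L$ fundamental domains gives
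\[
\Vert f\Vert^2\leq C\big(L\Vert f\Vert^2_{L^2(B)}+L^2\Vert\nabla f\Vert^2\big)~,
\]
which proves the first claim. For the second, $\dbar\partial$ is a constant multiple of the Laplacian times the area form. We solve $\dbar\partial f=\zeta$ and take $\eta=\partial f$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:approx}}

By Theorem \ref{thm:Calabi}, we have to approximate $|\omega|^2$, where $\omega$ is a holomorphic $E_\rho$-valued $1$-form. The invariant vectors of $\rho$ contribute a finite sum of squared moduli of holomorphic forms on $M$. We may thus assume that $\rho$ has no nonzero invariant vector. The Laplacian of $E_\rho$ is then injective and self-adjoint, so it has dense range. Given $\epsilon$ in $(0,1)$, there is therefore a smooth $E_\rho$-valued $(1,0)$-form $Y$ with
\[
\Vert\dbar x\wedge\omega-\dbar Y\Vert\leq\epsilon~.
\]

Fix a large integer $L\geq(1+\Vert Y\Vert)/\epsilon$. We claim that there are a flat unitary bundle $E'$ on $M$, of finite rank and finite monodromy, and smooth $E'$-valued $(1,0)$-forms $\omega'$ and $Y'$, such that
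\begin{gather*}
\big\Vert|\omega'|^2-|\omega|^2\big\Vert_{L^1}\leq\epsilon~,\qquad\Vert\dbar\omega'\Vert\leq\epsilon/L~,\\
\Vert\dbar x\wedge\omega'-\dbar Y'\Vert\leq2\epsilon~,\qquad\Vert Y'\Vert\leq1+\Vert Y\Vert~.
\end{gather*}
Indeed, $\omega$ and $Y$ are $W^{1,2}$ limits of finite sums of forms $\sum_\gamma(\gamma^{-1})^*\varphi\otimes\rho(\gamma)v$, where $\varphi$ is a smooth compactly supported form on $\widetilde M$. For such sums, the four quantities depend continuously on finitely many matrix coefficients of $\rho$. Theorem \ref{thm:FD} approximates these coefficients in a finite representation, which proves the claim.

Let $\chi$ be a fixed smooth real function supported in $(\frac13,\frac23)$, with $\int\chi^2=1$. Let $\chi_L$ be the $L$-periodic function equal to $L^{-1/2}\chi(s/L)$ on $[0,L]$. Uniformly in $s$,
\begin{equation}\label{eq:cutoff}
\sum_{k=1}^L\chi_L(s+k)^2=1+O(1/L)~,\qquad\sum_{k=1}^L\big|\chi_L^{(j)}(s+k)\big|^2=O(L^{-2j})\quad(j=1,2)~.
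\end{equation}
Take $E''$ as in Lemma \ref{lem:gap}, and let $e$ be a parallel unit section of $E''$ outside $\Sigma$. For $L$ large, $\chi_L(x)$ vanishes near $\Sigma$. So we can define on $M^L$ the form
\[
\Omega=\big(\chi_L(x)\,\omega'-\chi_L'(x)\,Y'\big)\otimes e~.
\]
It satisfies
\[
\dbar\Omega=\Big(\chi_L\,\dbar\omega'+\chi_L'\,\big(\dbar x\wedge\omega'-\dbar Y'\big)-\chi_L''\,\dbar x\wedge Y'\Big)\otimes e~.
\]
By \eqref{eq:cutoff}, $\Vert\dbar\Omega\Vert\leq C\epsilon/L$, with $C$ independent of $\epsilon$ and $L$. Lemma \ref{lem:gap} gives a holomorphic form $\Omega'=\Omega-\eta$ with $\Vert\eta\Vert\leq C\epsilon$. Hence $\Vert\Omega'-\chi_L(x)\omega'\otimes e\Vert\leq C\epsilon$.

Let $h_\epsilon$ be the tensor on $M$ obtained by summing $|\Omega'|^2$ over the deck group of $M^L$. By \eqref{eq:cutoff}, it is within $C\epsilon$ of $|\omega|^2$ in $L^1$. On a finite Galois cover of $M$ which covers $M^L$ and trivializes $E'\otimes E''$, it is a finite sum of squared moduli of holomorphic forms. Locally, $h_\epsilon=|f_\epsilon|^2|\d z|^2$, where $f_\epsilon$ is holomorphic, vector valued and bounded in $L^2$. Cauchy's estimates then bound $h_\epsilon$ in every $C^k$. So $h_\epsilon$ converges smoothly to $|\omega|^2$. \qed

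\section{Hecke correspondences}\label{sec:hecke}

Let $(X,g)$ be the complex hyperbolic space of complex dimension $n\geq2$, and $G=\mathsf{SU}(n,1)$. Let $M=\Gamma\backslash X$ be as in item \eqref{it:ball} of the Main Theorem. Thus $\Gamma$ is a torsion free congruence subgroup of $\mathbf G(\Q)$, where $\mathbf G(\R)$ is the product of $G$ and a compact group. We use the following results of Laurent Clozel \cite{Clozel}, and of Clozel, Hee Oh and Emmanuel Ullmo \cite{COU}; for the second, see also Alex Eskin and Oh \cite{EO}.

\begin{theorem}[\sc Property $(\tau)$]\label{thm:tau}
There is $\lambda_*>0$ such that, for every congruence subgroup $\Gamma'$ of $\Gamma$, the first positive eigenvalue of $\Gamma'\backslash X$ is at least $\lambda_*$.
\end{theorem}

\begin{theorem}[\sc Equidistribution of Hecke points]\label{thm:Hecke}
There is a sequence $(c_j)$ in $\mathbf G(\Q)$ such that the finite sets $\Gamma\backslash\Gamma c_j\Gamma$ equidistribute in $\Gamma\backslash G$.
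\end{theorem}

Let $S_j$ be a set of representatives of $\Gamma\backslash\Gamma c_j\Gamma$. Let $T$ be a smooth $\Gamma$-invariant tensor on $X$, or on $X\times X$ for the diagonal action. Theorem \ref{thm:Hecke} gives, smoothly on compact sets,
\begin{equation}\label{eq:average}
\frac1{|S_j|}\sum_{s\in S_j}s^*T\ \longrightarrow\ \int_{\Gamma\backslash G}h^*T\,\d h~,
\end{equation}
where $\d h$ is the invariant probability measure. The limit is $G$-invariant.

\subsection{Almost minimal immersions}

Let $\alpha$ be a nonzero harmonic $1$-form on $M$ with integer periods, and $a$ a primitive of $\alpha$ on $X$. For small $t>0$, consider the operator $(\d+it\alpha)^*(\d+it\alpha)$ on $M$. Since $\d^*\alpha=0$, perturbation theory gives a first eigenfunction $f_t=1+O(t^2)$, in every $C^k$, with eigenvalue
\[
\lambda(t)=\frac{t^2}{\Vol(M)}\int_M|\alpha|^2+O(t^3)~.
\]
Let $\psi_t$ be the positive multiple of $f_te^{ita}$ for which $|\d\psi_t|^2$ has mean $m=2n$ on $M$. It is an eigenfunction on $X$ with eigenvalue $\lambda(t)$, and $\Gamma$ acts on it by a unitary character $\chi_t$. The mean of $|\psi_t|^2$ is
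\[
R(t)^2\coloneqq m/\lambda(t)~.
\]
The normalizing factor is of order $1/t$. Hence all derivatives of $\psi_t$ of positive order are bounded on $X$, uniformly in $t$.

Define
\[
v_{t,j}=|S_j|^{-1/2}\,(\psi_t\circ s)_{s\in S_j}:X\to\C^{S_j}~,\qquad u_{t,j}=R(t)\,\frac{v_{t,j}}{|v_{t,j}|}~.
\]
These maps are equivariant under a representation of $\Gamma$ by monomial matrices with nonzero entries in $\chi_t(\Gamma)$. This representation has finite image when $t\in2\pi\Q$. Let $E_{t,j}$ be its flat bundle.

Fix $t$ and let $j\to\infty$. By \eqref{eq:average}, $|v_{t,j}|^2$ tends smoothly to $R(t)^2$. The metric induced by $v_{t,j}$ tends to a $G$-invariant symmetric tensor of trace $m$, that is, to $g$. Since $\Delta v_{t,j}=-mR(t)^{-2}v_{t,j}$, we obtain the following discrete version of Tsunero Takahashi's construction \cite{Takahashi}.

\begin{lemma}\label{lem:almost}
For fixed small $t$, as $j\to\infty$, the difference $u_{t,j}-v_{t,j}$ and the mean curvature of $u_{t,j}$ in the sphere of radius $R(t)$ tend to $0$ in every $C^k$. The induced metric tends smoothly to $g$.
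\end{lemma}

Sections of $E_{t,j}$ are identified with functions on $X$ which transform by $\chi_t$ under the congruence subgroup $\Gamma\cap c_j\Gamma c_j^{-1}$. On the corresponding quotient we have $\Vert(\d+it\alpha)f\Vert\geq\Vert\d f\Vert-t\Vert\alpha\Vert_\infty\Vert f\Vert$. By Theorem \ref{thm:tau} and the min-max principle, the second eigenvalue of the Laplacian of $E_{t,j}$ is at least $\lambda_*/4$, for all small $t$ and all $j$. As $\lambda(t)\to0$, the first eigenspace is $\C v_{t,j}$. Therefore
\begin{equation}\label{eq:gap}
\Vert\nabla\xi\Vert^2\geq\tfrac14\lambda_*\Vert\xi\Vert^2\quad\text{whenever $\xi$ is $L^2$-orthogonal to }\C v_{t,j}~.
\end{equation}

\subsection{Uniform nondegeneracy}

Let $\mathcal X_{t,j}$ be the space of normal fields of $u_{t,j}$ in the sphere which are $L^2$-orthogonal to $iu_{t,j}$, for the real scalar product. Let $\mathcal J_{t,j}$ be the Jacobi operator of $u_{t,j}$ followed by the orthogonal projection to $\mathcal X_{t,j}$. It is self-adjoint on $\mathcal X_{t,j}$.

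\begin{lemma}\label{lem:uniform}
There is $\epsilon>0$ such that, for every $t$ in $(0,\epsilon)$ and all $j$ large enough depending on $t$, the operator $\mathcal J_{t,j}$ has no eigenvalue in $[-\epsilon,\epsilon]$.
\end{lemma}

\begin{proof}
Otherwise there are $t_l\to0$, integers $j_l$ as large as we wish, and unit eigenvectors $\xi_l$ of $\mathcal J_{t_l,j_l}$ with eigenvalues tending to $0$. Write $u_l=u_{t_l,j_l}$ and $R_l=R(t_l)$. We take $j_l$ so large that the errors in Lemma \ref{lem:almost} tend to $0$ with $l$. We ask the same of the errors in \eqref{eq:average} for the two $\Gamma$-invariant tensors
\[
\operatorname{Im}(\bar\psi_{t_l}\d\psi_{t_l})\qquad\text{and}\qquad\re\big(\d_x\psi_{t_l}\otimes\d_y\bar\psi_{t_l}\big)~.
\]

Let $E$ be the ultralimit of the bundles $E_{t_l,j_l}$, viewed as a real bundle. The forms $\d u_l$ converge to a form $\d F$, where $F$ is a minimal isometric immersion of $X$ into a real Hilbert space $\mathcal H$. The sections $u_l/R_l$ and $iu_l/R_l$ converge to parallel sections $e$ and $e'$. These span all the parallel sections of $E$. Indeed, a partition of unity represents any parallel section by sections of $E_{t_l,j_l}$ whose derivatives tend to $0$, and \eqref{eq:gap} applies.

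The section $e$ is normal to $F$. So is $e'$, because $\langle e',\d F\rangle$ is a $G$-invariant $1$-form, and hence vanishes. In particular $e'$ is a Jacobi field of $F$.

By elliptic estimates the $\xi_l$ are bounded in every $C^k$. Their limit $\xi$ is a normal field of $F$, of unit $L^2$ norm, which is $L^2$-orthogonal to $e$ and $e'$. Moreover $\mathcal J\xi$ is a constant multiple of $e'$. Pairing with $e'$ shows that $\mathcal J\xi=0$.

We now show that $F$ is holomorphic in its span. By Lemma \ref{lem:pluri}, the complex bilinear product $B(x,y)=\langle\partial_xF,\partial_yF\rangle$ is a holomorphic tensor on $X\times X$. By our choice of $j_l$ it is $G$-invariant. In the ball model, invariance under scalar rotations reads
\[
e^{2i\vartheta}B(e^{i\vartheta}x,e^{i\vartheta}y)=B(x,y)~,
\]
which kills every Taylor coefficient of $B$. So the closed span of the values of $\partial F$ is an isotropic $\Gamma$-invariant subspace of $\mathcal H\otimes\C$. It defines an invariant orthogonal complex structure on the closed span of the values of $\d F$, for which $F$ is holomorphic.

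Accordingly $E$ splits as a sum of flat bundles $E_0\oplus E_1$, with $F$ holomorphic in $E_0$. On $E_1$ the Jacobi operator is the Laplacian. Since $H^1(M,\T M)=0$, Proposition \ref{prop:Simons} shows that $\xi$ is the normal part of a parallel section of $E$. Thus $\xi$ is a linear combination of $e$ and $e'$. It is orthogonal to both and has norm $1$, a contradiction.
\end{proof}

\begin{proposition}\label{prop:fixed}
For every small enough $t>0$ in $2\pi\Q$, the manifold $(M,g)$ is a minimal limit of radius $R(t)$.
\end{proposition}

\begin{proof}
Fix $t$ and write $u=u_{t,j}$. For small $\xi$ in $\mathcal X_{t,j}$, let $u^\xi=R(t)(u+\xi)/|u+\xi|$. Let $\mathcal G_j(\xi)$ be the $L^2$ gradient, in $\mathcal X_{t,j}$, of the volume of $M$ for the metric induced by $u^\xi$. Fix $k>m/2+2$ and regard $\mathcal G_j$ as a map from $W^{k,2}$ to $W^{k-2,2}$.

The volume density is a smooth function of the scalar products of $u$, $\xi$ and their first derivatives. Hence $\mathcal G_j$ is bounded in $C^2$ on a fixed ball, independently of $j$. By Lemma \ref{lem:almost}, $\mathcal G_j(0)\to0$. By the second variation formula, $\d_0\mathcal G_j$ differs from $\mathcal J_{t,j}$ by a term of order zero, quadratic in the mean curvature. Lemma \ref{lem:uniform} and the estimates of Section \ref{sec:flat} thus give a uniform bound on $(\d_0\mathcal G_j)^{-1}$.

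By the inverse function theorem, for $j$ large, $\mathcal G_j$ has a unique small zero $\xi_j$, and $\xi_j\to0$ in $W^{k,2}$. It is smooth by elliptic regularity. By uniqueness, the convergence holds for every $k$.

The volume is also invariant under diffeomorphisms of $M$ and under multiplication by unit complex numbers. Together with $\mathcal X_{t,j}$, these account for all equivariant variations of $u$. The corresponding linear map has a uniformly bounded right inverse, since the tangential part of $iu$ tends to $0$. So they also account for all equivariant variations of $u^{\xi_j}$, which is therefore minimal. Its monodromy is finite, so it descends to a finite cover of $M$. Its induced metric tends smoothly to $g$.
\end{proof}

\section{Proof of Main Theorem}

\subsection{Complex hyperbolic manifolds}

The function $R(t)$ is continuous for small $t>0$, and tends to infinity as $t\to0$. So its values at small $t\in2\pi\Q$ are dense in a half-line $[R_0,\infty)$. By a diagonal argument, the set of radii for which $M$ is a minimal limit is closed in $(0,\infty]$. Item \eqref{it:ball} follows from Proposition \ref{prop:fixed}.

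\subsection{Surfaces}

The condition in item \eqref{it:surface} is necessary by Proposition \ref{prop:necessary}. Conversely, let $g$ be a Calabi metric. By Theorem \ref{thm:approx}, we can approximate it in $C^k$, on a finite cover $M'$, by a sum $\sum|\omega_a|^2$.

Passing to a further cover, we may assume that $M'$ has a deck transformation of order $3$. Then $M'$ is not hyperelliptic. Indeed, an automorphism of order $3$ of a hyperelliptic curve fixes a point of the quotient sphere, hence the one or two points above it.

Add to $\sum|\omega_a|^2$ a small multiple of the sum of the squared moduli of a basis of $H^0(\Omega^1_{M'})$. The result is induced by a flat K\"ahler metric on the Jacobian, so it is a rigid Albanese metric. The Abel--Jacobi map is an embedding. Theorem \ref{thm:bend} and a diagonal argument prove item \eqref{it:surface}.

\subsection{Hermitian symmetric spaces}

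If a closed quotient of a Hermitian symmetric space of noncompact type is a minimal limit of infinite radius, its metric is a Calabi metric by Proposition \ref{prop:necessary}. The symmetric space then admits a holomorphic isometric immersion into Hilbert space. Antonio Di Scala and Andrea Loi \cite{DL} proved that this happens only for products of complex hyperbolic spaces.

Conversely, products of rigid Albanese metrics are rigid Albanese metrics. By Theorem \ref{thm:bend}, it is thus enough to find, for each factor, a closed quotient whose metric is approximated by rigid Albanese metrics on finite covers. For the hyperbolic plane, this was done above, in view of Remark \ref{rem:examples}.

For $n\geq2$, take $M$ as in Section \ref{sec:hecke}, and a nonzero holomorphic $1$-form $\beta$ on $M$. By \eqref{eq:average}, $|S_j|^{-1}\sum_{s\in S_j}|s^*\beta|^2$ converges smoothly to a positive multiple of $g$. The forms $s^*\beta$ are defined on a common finite cover. For $j$ large, the Albanese map of this cover is therefore an immersion, a fact due to Philippe Eyssidieux, see \cite{LP}. Rescaling and adding a small term as above, we obtain a rigid Albanese metric close to $g$. This proves item \eqref{it:symmetric}. \qed

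\begin{thebibliography}{99}

\bibitem{ALRT}
Michele Ancona, Fran\c cois Labourie, Anna Roig-Sanchis, and J\'er\'emy Toulisse.
\newblock Minimal surfaces with negative curvature in large dimensional spheres.
\newblock arXiv preprint, 2025.

\bibitem{BSW}
Hyungryul Baik, Farbod Shokrieh, and Chenxi Wu.
\newblock Limits of canonical forms on towers of Riemann surfaces.
\newblock arXiv:1808.00477.

\bibitem{BC}
Charles Bordenave and Beno\^it Collins.
\newblock Eigenvalues of random lifts and polynomials of random permutation matrices.
\newblock {\em Ann. of Math. (2)}, 190:811--875, 2019.

\bibitem{Bryant}
Robert~L. Bryant.
\newblock Minimal surfaces of constant curvature in $S^n$.
\newblock {\em Trans. Amer. Math. Soc.}, 290:259--271, 1985.

\bibitem{Calabi}
Eugenio Calabi.
\newblock Isometric imbedding of complex manifolds.
\newblock {\em Ann. of Math. (2)}, 58:1--23, 1953.

\bibitem{CV}
Eugenio Calabi and Edoardo Vesentini.
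\newblock On compact, locally symmetric K\"ahler manifolds.
\newblock {\em Ann. of Math. (2)}, 71:472--507, 1960.

\bibitem{Caniato}
Riccardo Caniato.
\newblock Negatively curved minimal surfaces in the round four-sphere.
\newblock arXiv:2610.12238, 2026.

\bibitem{Clozel}
Laurent Clozel.
\newblock D\'emonstration de la conjecture $\tau$.
\newblock {\em Invent. Math.}, 151:297--328, 2003.

\bibitem{COU}
Laurent Clozel, Hee Oh, and Emmanuel Ullmo.
\newblock Hecke operators and equidistribution of Hecke points.
\newblock {\em Invent. Math.}, 144:327--351, 2001.

\bibitem{DR}
Marcos Dajczer and Lucio Rodr\'iguez.
\newblock Rigidity of real Kaehler submanifolds.
\newblock {\em Duke Math. J.}, 53:211--220, 1986.

\bibitem{DL}
Antonio~J. Di~Scala and Andrea Loi.
\newblock K\"ahler maps of Hermitian symmetric spaces into complex space forms.
\newblock {\em Geom. Dedicata}, 125:103--113, 2007.

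\bibitem{EO}
Alex Eskin and Hee Oh.
\newblock Ergodic theoretic proof of equidistribution of Hecke points.
\newblock {\em Ergodic Theory Dynam. Systems}, 26:163--167, 2006.

\bibitem{GKMP}
David Gao, Srivatsav Kunnawalkam~Elayavalli, Aareyan Manzoor, and Gregory Patchell.
\newblock A new source of purely finite matricial fields.
\newblock arXiv:2603.24502, 2026.

\bibitem{Kazhdan}
David Kazhdan.
\newblock Some applications of the Weil representation.
\newblock {\em J. Analyse Math.}, 32:235--248, 1977.

\bibitem{LP}
Claudio Llosa~Isenrich and Pierre Py.
\newblock Subgroups of hyperbolic groups, finiteness properties and complex hyperbolic lattices.
\newblock arXiv:2204.05788.

\bibitem{LS}
Alexander Lubotzky and Yehuda Shalom.
\newblock Finite representations in the unitary dual and Ramanujan groups.
\newblock In {\em Discrete geometric analysis}, Contemp. Math. 347, pages 173--189. Amer. Math. Soc., 2004.

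\bibitem{Py}
Pierre Py.
\newblock Coxeter groups and K\"ahler groups.
\newblock {\em Math. Proc. Cambridge Philos. Soc.}, 155:557--566, 2013.

\bibitem{Simons}
James Simons.
\newblock Minimal varieties in Riemannian manifolds.
\newblock {\em Ann. of Math. (2)}, 88:62--105, 1968.

\bibitem{Song}
Antoine Song.
\newblock Random harmonic maps into spheres.
\newblock arXiv:2402.10287, 2024.

\bibitem{Takahashi}
Tsunero Takahashi.
\newblock Minimal immersions of Riemannian manifolds.
\newblock {\em J. Math. Soc. Japan}, 18:380--385, 1966.

\end{thebibliography}

\end{document}
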